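# The central eigenvectors of the random Toeplitz matrix have dimension one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fractal dimension of the eigenvectors at the centre of the spectrum of an $n\times n$ symmetric Gaussian Toeplitz matrix. In Fourier space their mass is carried by $n^{1/2+o(1)}$ frequencies and has dimension $1/2$ on every intermediate scale, while a typical frequency has weight $n^{-3/2+o(1)}$. The value $1/2$ is the one predicted by the work of Bogomolny and Giraud. The proof rests on an identity that converts the Green function into a change of sign of the random symbol. Energies away from the centre remain open.

## 1 Introduction

Let $\xi_0,\xi_1,\dots$ be independent standard Gaussian variables, and let
$$\mathbf T_n=((\xi_{|j-k|}))_{0\le j,k<n}.$$
Bryc, Dembo and Jiang (2006) and Hammond and Miller (2005) proved that the eigenvalue distribution of $n^{-1/2}\mathbf T_n$ has a limit $\gamma$. Sen and Virág (2011) showed that $\gamma$ has a bounded density, by treating $\mathbf T_n$ in the Fourier basis like a random Schrödinger operator. The basic question about such an operator is how far its eigenvectors spread.

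For $u\in\mathbb R^n$ put $\hat u(j)=(2n)^{-1/2}\sum_k u_ke^{-i\pi jk/n}$, and set
$$\nu_u(j)=2|\hat u(j)|^2\quad(0<j<n),\qquad \nu_u(j)=|\hat u(j)|^2\quad(j=0,n).$$
If $u$ is a unit vector, then $\nu_u$ is a probability measure on $\{0,\dots,n\}$.

Sen and Virág (2013, Conjecture 2) conjectured that, for every eigenvector, $\nu_u$ is essentially supported on $n^{o(1)}$ points. Numerical and heuristic work of Bogomolny (2020) and Bogomolny and Giraud (2021) suggests instead that $\mathbf T_n$ behaves like a system at the Anderson transition, with fractal eigenvectors and level compressibility $\chi=1/2$. Bogomolny and Giraud (2011) conjectured that the information dimension $D_1$ of such systems satisfies $\chi+D_1=1$. Together these predict $D_1=1/2$. We prove this at the centre of the spectrum.

Fix $L>0$, and let $N_L$ be the number of eigenvalues of $\mathbf T_n$ in $[-L,L]$. We will see that $\mathbb EN_L$ has order $\sqrt n$. A *typical central eigenvector* is a random unit vector $u$ with law
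$$\mathbb Ef(u)=\frac1{\mathbb EN_L}\,\mathbb E\sum_{|\lambda|\le L}f(u_\lambda),$$
where the sum runs over the eigenpairs $(\lambda,u_\lambda)$ of $\mathbf T_n$.

**Theorem 1.** *Let $u$ be a typical central eigenvector. Given $u$, let $J$ have law $\nu_u$, and let $J'$ be uniform on $\{0,\dots,n\}$. Then, in probability,*
$$\frac{\log\nu_u(J)}{\log n}\to-\frac12,\qquad \frac{\log\nu_u(J')}{\log n}\to-\frac32,$$
*and, for every $0<\kappa<1$,*
$$\frac{\log\nu_u([J-n^\kappa,J+n^\kappa])}{\log n}\to-\frac{1-\kappa}2 .$$

In particular, the Shannon entropy of $\nu_u$ is $(\frac12+o(1))\log n$, which is the statement $D_1=1/2$. For each fixed $p\in(0,1)$, the smallest set of mass at least $p$ has $n^{1/2+o(1)}$ elements.

The exponents $1/2$ and $3/2$ add up to $2$, in agreement with the symmetry relation of Mirlin, Fyodorov, Mildenberger and Evers (2006). Fractal exponents have been established in models with independent entries, such as the tridiagonal $\beta$-ensembles (Breuer, Forrester and Smilansky 2007) and the Rosenzweig–Porter model (von Soosten and Warzel 2019). We know of no earlier determination of such an exponent for Toeplitz matrices.

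The proof has three steps.

1. The Green function between frequencies $a$ and $b$ is, up to a tight factor, $|a-b|^{-1/2}$ times a ratio of two determinants. The numerator is obtained by changing the sign of the symbol between $a$ and $b$. At zero energy this does not change the law of the symbol, which gives the decay exponent in mean.
2. The sign changes form a group. An interpolation argument on this group shows that the exponent is deterministic.
3. Spectral averaging, as in Sen and Virág (2011), transfers the result to the eigenvectors.

The sign symmetry confines the proof to the centre of the spectrum. At energy $E\sqrt n$, a heuristic use of the Fisher–Hartwig formula (see Deift, Its and Krasovsky 2011) suggests the dimension $2p(1-p)$, where $p=\Gamma(E)-\frac12E\,\Gamma'(E)$ and $\Gamma$ is the distribution function of $\gamma$. We do not prove this. The rest of the multifractal spectrum and the case of non-Gaussian entries also remain open.

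Throughout, $Z=n^{\alpha+o(1)}$ means that $\log|Z|/\log n-\alpha\to0$ in probability, and inequalities are read in the same way. The letters $c,C$, when used for constants, denote positive numbers that do not depend on $n$.

## 2 Connection between Toeplitz matrices and orthogonal polynomials

Let $\mathbf T_n^\circ$ be $\mathbf T_n$ with the diagonal entries replaced by $\sqrt2\,\xi_0$. We work with $\mathbf T_n^\circ$ until the last step of the proof. Embedding it in a circulant matrix of size $2n$ gives (Sen and Virág 2011, Section 2)
$$\langle u,\mathbf T_n^\circ u\rangle=\sqrt{2n}\,\sum_{j=0}^n d_j\,\nu_u(j).\tag{1}$$
The $d_j$ are independent centred Gaussians, of variance $2$ for $j=0,n$ and of variance $1$ otherwise. We call $d$ the *symbol*.

We place (1) in a larger family. Let $X=(x_j)$ be $2m$ strictly decreasing real nodes, indexed by consecutive integers, and let $\omega_j=\prod_{k\ne j}|x_j-x_k|$. On the real polynomials of degree less than $m$, define an inner product, vectors $v_j$ and an operator by
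$$\langle P,Q\rangle=\frac12\sum_j\frac{P(x_j)Q(x_j)}{\omega_j},\qquad \langle v_j,P\rangle=\frac{P(x_j)}{\sqrt{\omega_j}},\qquad \mathbf H(X,d)=\sum_jd_jv_jv_j^{\top}.$$
The divided difference $\sum_j(-1)^jP(x_j)Q(x_j)/\omega_j$ vanishes, so the odd and even indices contribute equally to the inner product. Hence $(v_j)_{j\text{ odd}}$ and $(v_j)_{j\text{ even}}$ are orthonormal bases. By Lagrange interpolation, $\mathbf H(X,d)$ is orthogonally equivalent to
$$\mathbf D_{\rm odd}+\mathbf O\,\mathbf D_{\rm even}\mathbf O^{\top},\qquad O_{ij}=\frac{\rho_i\rho_j}{x_j-x_i},\qquad\rho_j^2=\prod_{k\ne j}|x_j-x_k|^{(-1)^{j-k+1}}.\tag{2}$$
Here $i$ is odd, $j$ is even, and the diagonal matrices contain the corresponding entries of $d$.

The spectrum of $\mathbf T_n^\circ$ is almost surely simple, since its discriminant is a nonzero polynomial in the entries. So each eigenvector is symmetric or antisymmetric under $k\mapsto n-1-k$. Fix one of these two subspaces, and let $m$ be its dimension. Its elements correspond to the polynomials $P$ of degree less than $m$ through
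$$\Big|\sum_k u_ke^{-ik\theta}\Big|=|w(\theta)P(\cos\theta)|,$$
where $w$ is $1$ or $\sin\theta$ for odd $n$, and $\cos\frac\theta2$ or $\sin\frac\theta2$ for even $n$. Let $X_n$ consist of the nodes $x_j=\cos(\pi j/n)$, $0\le j\le n$, for which $w(\pi j/n)\ne0$. In each case there are $2m$ of them.

For the full set of $n+1$ nodes, $1/\omega_j$ is constant in the interior and half as large at the two ends. Deleting the node $\pm1$ multiplies it by $1\mp x_j$. So after rescaling $P$ we have $\nu_u(j)=\frac12\langle v_j,P\rangle^2$. By (1), the restriction of $\mathbf T_n^\circ$ to our subspace is
$$\sqrt{n/2}\;\mathbf H,\qquad \mathbf H=\mathbf H(X_n,d).$$
In $\mathbb R^n$, the vector $v_j$ is a normalized sine or cosine wave of frequency $\pi j/n$. Summing a geometric series shows that, for the nodes $X_n$,
$$|O_{ij}|\le 2/|i-j|.\tag{3}$$

Our main object is the Green function
$$G(a,b)=\langle v_a,\mathbf H^{-1}v_b\rangle .$$
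For a set $S$ of $2k$ indices, let $\pi_S(x)=\prod_{s\in S}(x-x_s)$, and consider the moment matrix
$$\mathbf M^S=\Big(\sum_j\frac{d_j\,\pi_S(x_j)}{\omega_j}\,x_j^{\,p+q}\Big)_{0\le p,q<m-k}.$$
Its leading minors are almost surely nonzero. Put
$$D(S)=\det\mathbf M^S,\qquad K^S(x,y)=\sum_{p,q}(\mathbf M^S)^{-1}_{pq}x^py^q,\qquad g^S(x,y)=(x-y)K^S(x,y).$$
We omit the superscript when $S$ is empty. Then
$$G(a,b)=\frac{K(x_a,x_b)}{\sqrt{\omega_a\omega_b}},\qquad K^S(x_a,x_b)=\frac{D(S\cup\{a,b\})}{D(S)}\quad(a\neq b,\ \ a,b\notin S).\tag{4}$$
The second identity is the classical determinant formula for the reproducing kernel. The Christoffel–Darboux formula (Szegő 1975) gives $g(x,y)=\mathbf p(x)\wedge\mathbf p(y)$, where $\mathbf p$ is a pair of polynomials and $\wedge$ is the $2\times2$ determinant. Both formulas are algebraic, so they hold for signed weights.

It follows that the numbers $g_{ab}=(x_a-x_b)G(a,b)$ satisfy the Plücker relation
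$$g_{ab}g_{ce}-g_{ac}g_{be}+g_{ae}g_{bc}=0.\tag{5}$$
We also need the following form of Christoffel's formula.

**Lemma 2.** *Let $|S|=2k$ and $a\ne c$. There are polynomials $A,B$ of degree at most $k$, with $B(x_c)=1$, such that*
$$A(x)\,g(x_a,x)+B(x)\,g(x_c,x)=\pi_S(x)\,g^S(x_c,x).$$

*Proof.* First let $S=\{s,t\}$. The reproducing property shows that
$$K^S(x,y)=\frac{K(x,y)-K(x,x_t)K(x_s,y)/K(x_s,x_t)}{(x-x_s)(y-x_t)}.$$
After applying an element of $SL_2(\mathbb R)$, we may assume that $\mathbf p=(P,Q)$ with $P(x_s)=Q(x_t)=0$. Substitution gives
$$g^S(x,y)=\mathbf p^S(x)\wedge\mathbf p^S(y),\qquad \mathbf p^S(x)=\Big(\frac{P(x)}{x-x_s},\frac{Q(x)}{x-x_t}\Big).$$
Iterating, we obtain for general $S$ a matrix polynomial $\Theta$ of degree at most $k$ with $\mathbf p=\Theta\,\mathbf p^S$ and $\det\Theta=\pi_S$. Define $A$ and $B$ by
$$\Theta(x)\,\mathbf p^S(x_c)=A(x)\,\mathbf p(x_a)+B(x)\,\mathbf p(x_c).$$
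Setting $x=x_c$ gives $B(x_c)=1$. Taking the wedge product with $\mathbf p(x)$ gives the identity. ∎

Fix a small $\delta>0$ and call $[\delta n,(1-\delta)n]$ the *bulk*. Let $S$ be a set of $h$ bulk indices, with $h$ even. Define $d^S$ by multiplying each $d_j$ by $(-1)^{\#\{s\in S:\,s<j\}}$ and then deleting the entries indexed by $S$. The sequence $d^S$ has the law of the symbol for size $n-h$. Put
$$F(d^S)=\log|\det\mathbf H(X_{n-h},d^S)|,$$
where $X_{n-h}$ has the same symmetry type as $X_n$.

**Proposition 3.** *With errors that are bounded in $L^1$ by a constant depending only on $\delta$ and $h$,*
$$\log\Big|\frac{D(S)}{D(\emptyset)}\Big|=\frac12\sum_{s\in S}\log\omega_s-\frac12\sum_{\substack{s,t\in S\\ s<t}}\log|x_s-x_t|-\frac h4\log n+F(d^S)-F(d)+O(1),\tag{6}$$
$$F(d^{\{a,a+1\}})=F(d)+O(1)\qquad\text{for $a$ in the bulk.}\tag{7}$$

The proof is in the appendix. By (4) and (6), distinct bulk indices satisfy
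$$\log|G(a,b)|=-\tfrac12\log|a-b|+F(d^{\{a,b\}})-F(d)+O(1).\tag{8}$$
Since $d^{\{a,b\}}$ and $d^{\{a,a+1\}}$ have the same law, this already gives
$$\mathbb E\log|G(a,b)|=-\tfrac12\log|a-b|+O(1).$$

## 3 Decay of the Green function

We now show that the exponent $1/2$ also holds in probability.

**Theorem 4.** *Let $I=I_n$ be an interval in the bulk with $|I|=n^{\kappa+o(1)}$, where $0<\kappa\le1$. Let $a,b$ be uniform in $I$, independent of each other and of $d$. Then*
$$|G(a,b)|=n^{-\kappa/2+o(1)}.$$

The only a priori bounds we need come from averaging over one variable.

**Lemma 5.** *Let $R_{ab}(y)=G(a,y)G(y,b)/G(a,b)$. For all indices $a,b,y$ and all $t>0$,*
$$\mathbb P(|R_{ab}(y)|>t)\le4/t.$$
*The variables $G(a,b)$ form a tight family, and so do the variables $1/G(a,a)$ with $a$ in the bulk.*

*Proof.* As a function of $d_y$, $G(a,b)$ is a ratio of two affine functions. Therefore
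$$R_{ab}(y)=-\frac{\partial}{\partial d_y}\log|G(a,b)|=\frac1{d_y-s}-\frac1{d_y-s'},$$
where $s,s'\in\mathbb R\cup\{\infty\}$ do not depend on $d_y$. This gives the tail bound.

The identities $G(a,a)=R_{aa}(a)$ and $G(a,b)^2=G(a,a)R_{aa}(b)$ show that $G(a,b)$ is tight. By (7) and (8), $\log|G(a,a+1)|$ is tight in the bulk. Hence so is $1/G(a,a)=R_{aa}(a+1)/G(a,a+1)^2$. ∎

We sample points on several scales. Fix an integer $q$ and put $\alpha=\kappa/q$. Starting from $I^q=I$, construct random intervals $I^1\subset\dots\subset I^q$ as follows. Partition $I^{i+1}$ into intervals of length $n^{i\alpha+o(1)}$, and choose $I^i$ among them with probability proportional to length.

Given the intervals, take an infinite sequence of independent uniform points in each $I^i$. These are the *points of level $i$*. All of these choices are independent of $d$. Note that, given $I^{i+1}$, a single point of level $i$ is uniform in $I^{i+1}$.

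Any finitely many of the points are distinct with probability tending to one. For a finite set $S$ of the points, of even size, put
$$\lambda_n(S)=\frac{F(d^S)-F(d)}{\log n}.$$
We regard this family as indexed by the labels of the points. We write $ab$ for $\{a,b\}$, and $S+S'$ for the symmetric difference.

**Lemma 6.** *Each $\lambda_n(S)$ is tight. Let $\lambda$ be a subsequential limit in law of the family. Then, for every $S_0$,*
$$\big(\lambda(S+S_0)-\lambda(S_0)\big)_S\ \overset{d}{=}\ \big(\lambda(S)\big)_S.\tag{9}$$
*Moreover, $|\lambda(ab)|\le i\alpha/2$ if $a$ and $b$ have level at most $i$.*

*Proof.* Fix a finite set $Z\supset S_0$ of points. Form $\tilde d$ by inserting $|S_0|$ consecutive new standard Gaussians into $d^{S_0}$ near position $(1-\delta/2)n$. For $z\in Z$, put
$$\tilde z=z-\#\{s\in S_0:s<z\}.$$
Given the points, $\tilde d$ has the law of $d$. The map $Z\mapsto\tilde Z$ moves each point by a bounded amount and is injective on well separated configurations. The lengths of all the intervals tend to infinity, so the laws of $(\tilde d,\tilde Z)$ and $(d,Z)$ differ by $o(1)$ in total variation.

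Let $S\subset Z$ have even size. If we delete the new entries from $\tilde d^{\tilde S}$, we obtain $d^{S'}$, where
$$S'=(S+S_0)\cup\bigcup_{z\in S\cap S_0}\{z,z+1\}.$$
Thus $\tilde d^{\tilde S}$ and $d^{S+S_0}$ reduce to the same sequence after boundedly many deletions of adjacent pairs. By (7), applied with a smaller $\delta$, the difference $F(\tilde d^{\tilde S})-F(d^{S+S_0})$ is tight. This proves (9) for $\lambda_n$, up to errors that vanish in probability.

By (8) and Lemma 5, $\lambda_n(ab)\le i\alpha/2+o(1)$ in probability. Taking $S=S_0=ab$ shows that $\lambda_n(ab)$ is asymptotically symmetric, which gives the lower bound. A general $\lambda_n(S)$ is a finite sum of increments $\lambda_n(S_0+ab)-\lambda_n(S_0)$, so it is tight as well. ∎

Fix such a limit $\lambda$. By (9), an almost sure linear identity or inequality for the $\lambda(S)$, with coefficients summing to zero, remains true when each $S$ is replaced by $S+S_0$. We call this *shifting by $S_0$*. The next lemma is the key step.

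**Lemma 7.** *Any four distinct points $a,b,c,e$ of the same level satisfy, almost surely,*
$$\lambda(ab)+\lambda(ce)=\lambda(ae)+\lambda(bc).$$

*Proof.* Define
$$\Delta(S)=\lambda(S+bc)+\lambda(S+ae)-\lambda(S+ab)-\lambda(S+ce),$$
$$f(S)=\big(\lambda(S+ab)-\lambda(S),\ \lambda(S+ce)-\lambda(S)\big)\in[-\tfrac12,\tfrac12]^2.$$
Exchanging $b$ and $e$ changes the sign of $\Delta(\emptyset)$. So it is enough to show that $p=\mathbb P(\Delta(\emptyset)>4\epsilon)$ vanishes for each $\epsilon>0$.

We claim that if $S$ consists of $2k$ further points of the same level, then
$$\mathbb P\big(\Delta(\emptyset)>4\epsilon,\ \|f(S)-f(\emptyset)\|_\infty<\epsilon\big)\le k^{-1/2}.\tag{10}$$
Assume this, and take disjoint sets $S_1,\dots,S_N$ of $k$ further points each, with $k$ even. By (9) and (10), outside an event of probability $N^2k^{-1/2}$, the values $f(S_j)$ for which $\Delta(S_j)>4\epsilon$ are $\epsilon$-separated. There are then at most $(1+1/\epsilon)^2$ such $j$. Taking expectations,
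$$p\le(1+1/\epsilon)^2/N+N^2k^{-1/2}.$$
Letting $k\to\infty$ and then $N\to\infty$ gives $p=0$.

It remains to prove (10). The event in (10) is open, so it suffices to prove the bound for the finite-$n$ versions $\Delta_n,f_n$, with an error $o(1)$. Let $i$ be the level of the points, and put
$$\beta(j)=\frac{g(x_c,x_j)}{g(x_a,x_j)},\qquad\tau=|\beta(b)\beta(e)|^{1/2}.$$
All distances between our points are $n^{i\alpha+o(1)}$. Hence (4) and (6) give
$$\Big|\frac{\beta(b)}{\beta(e)}\Big|=n^{\Delta_n(\emptyset)+o(1)},\qquad\Big|\frac{\pi_S(x_e)\,g^S(x_c,x_e)}{g(x_c,x_e)}\Big|=n^{f_{n,2}(S)-f_{n,2}(\emptyset)+o(1)},\tag{11}$$
where $f_{n,2}$ is the second coordinate of $f_n$.

Given $d$, $I^i$ and $a,b,c,e$, the number of $s\in S$ with $|\beta(s)|\ge\tau$ is binomial with $2k$ trials. It equals $k$ with probability at most $\binom{2k}k4^{-k}\le k^{-1/2}$.

Suppose that this number exceeds $k$ and that $\Delta_n(\emptyset)>4\epsilon$. Take $A,B$ from Lemma 2, and let $\|\cdot\|$ be the supremum norm on the interval spanned by the nodes of $I^i$. For $s\in S$ we have $A(x_s)+B(x_s)\beta(s)=0$. So $|B|\le\|A\|/\tau$ at $k+1$ of these nodes, and Lagrange interpolation gives
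$$1\le\|B\|\le n^{o(1)}\|A\|/\tau .$$
The polynomial $A$ has bounded degree and does not depend on the uniform point $e$, so $|A(x_e)|\ge n^{-o(1)}\|A\|$. By (11), $|\beta(e)|\le n^{-2\epsilon+o(1)}\tau$. Thus $B(x_e)\beta(e)$ is negligible compared with $A(x_e)$, and
$$\Big|\frac{\pi_S(x_e)\,g^S(x_c,x_e)}{g(x_c,x_e)}\Big|=\frac{|A(x_e)+B(x_e)\beta(e)|}{|\beta(e)|}\ge n^{-o(1)}\frac{\tau}{|\beta(e)|}\ge n^{2\epsilon-o(1)}.$$
By (11), this forces $\|f_n(S)-f_n(\emptyset)\|_\infty\ge\epsilon$, outside an event of vanishing probability.

If the number is less than $k$, exchange $(a,b)$ with $(c,e)$. This replaces $\beta$ and $\tau$ by their inverses, and the same argument applies to the first coordinate of $f_n$. This proves (10). ∎

*Proof of Theorem 4.* Let $\psi(S)=\mathbb E\lambda(S)^2$, and let $V_i=\psi(ab)$ for two points of level $i$. By (9),
$$\mathbb E\Big(\sum_Sc_S\lambda(S)\Big)^2=-\frac12\sum_{S,S'}c_Sc_{S'}\,\psi(S+S')\qquad\text{whenever }\sum_Sc_S=0.\tag{12}$$

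Let $a,b$ have level $i$, and let $c,e,e'$ have level $i+1$. The points $a,c,e,e'$ have the joint law of four points of level $i+1$. So Lemma 7 gives
$$\lambda(ac)-\lambda(ae)=\lambda(ce')-\lambda(ee').$$
The same holds with $b$ in place of $a$. This proves the first identity below, and the second follows from it by shifting by $ac$:
$$\lambda(ac)+\lambda(be)=\lambda(ae)+\lambda(bc),\qquad\lambda(\emptyset)+\lambda(abce)=\lambda(ab)+\lambda(ce).\tag{13}$$

Put $z=\lambda(ac)+\lambda(be)-\lambda(ab)-\lambda(ce)$. By (8),
$$n|g_{ab}|=|a-b|^{1/2}\,n^{\lambda_n(ab)+o(1)},$$
and similarly for the other pairs. Here $|a-b|=n^{i\alpha+o(1)}$, while the other five distances among $a,b,c,e$ are $n^{(i+1)\alpha+o(1)}$. So (5) and (13) give $z\ge-\alpha/2$. By (13), shifting by $ac$ turns $z$ into $-z$. Hence $|z|\le\alpha/2$.

Now apply (12) to $z$ and to the second identity in (13). This gives
$$\mathbb Ez^2=4V_{i+1}-2\psi(abce),\qquad0=2V_i+2V_{i+1}-2\psi(abce).$$
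Therefore $V_{i+1}-V_i=\frac12\mathbb Ez^2\le\alpha^2/8$. Since $V_1\le\alpha^2/4$, we obtain $V_q\le1/q$.

For two uniform points of $I$, the law of $\lambda_n(ab)$ does not depend on $q$. So each of its subsequential limits is zero. The theorem follows from (8). ∎

## 4 Proof of the main theorem

Theorem 4 describes a typical entry of the vector $\mathbf H^{-1}v_a$. The norm of this vector comes from rare large entries, so it needs a separate argument. We begin with an upper bound.

**Lemma 8.** *Let $I$ be as in Theorem 4, let $r=|I|$, and let $a$ be uniform in $I$. For every fixed $C$,*
$$\sum_{|y-a|\le Cr}G(a,y)^2\le r^{1/2}n^{o(1)}.$$

*Proof.* Take two more independent uniform points $b,c\in I$. By (5), $g_{ya}g_{bc}=g_{yb}g_{ac}-g_{yc}g_{ab}$. Multiplying by $G(a,y)$ gives, for $y\ne a$,
$$G(a,y)^2=\frac{g_{ab}\,g_{ac}}{g_{bc}\,(x_y-x_a)}\Big[\frac{x_y-x_b}{x_a-x_b}R_{ab}(y)-\frac{x_y-x_c}{x_a-x_c}R_{ac}(y)\Big].$$
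By Theorem 4, $|g_{ab}g_{ac}/g_{bc}|=r^{1/2}n^{-1+o(1)}$. Since $a$ is in the bulk, $n|x_y-x_a|$ is comparable to $|y-a|$. So the sum in the lemma is at most
$$G(a,a)^2+r^{1/2}n^{o(1)}\sum_{y\ne a}\frac{|R_{ab}(y)|+|R_{ac}(y)|}{|y-a|}.$$
By Lemma 5, $G(a,a)$ is tight, and with probability tending to one all the terms $|R|$ are below $n^2$. Truncated at that level, each has mean $O(\log n)$. The last sum is therefore $n^{o(1)}$. ∎

For the lower bound, and for the passage to eigenvectors, we use rank-one spectral averaging. Let $I$ be any set of $r$ indices, and put
$$\mathbf V=\sum_{j\in I}v_jv_j^{\top},\qquad\mathbf G_t=(\mathbf H-t\mathbf V)^{-1},\qquad\nu_u^I(j)=\frac{\langle v_j,u\rangle^2}{\langle u,\mathbf Vu\rangle}.$$
Thus $G_t(a,b)=\langle v_a,\mathbf G_tv_b\rangle$ is the Green function of the symbol $d-t\mathbf 1_I$. Call $t$ a *root* if $\mathbf H-t\mathbf V$ has a null vector $u_t\ne0$.

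By the rank-one resolvent formula, neither
$$\Sigma_a(t)=d_a-1/G_t(a,a)$$
nor the line spanned by $\mathbf G_tv_a$ depends on $d_a$. Let $\varphi_a$ be the density of $d_a$, and let $\mathbb E_a$ denote expectation over $d_a$ alone.

The next lemma contains versions of the estimates of Wegner (1981) and Minami (1996). The proof of the latter follows Combes, Germinet and Klein (2009).

**Lemma 9.** *Almost surely, the null space at each root is one-dimensional. Let $U$ be a bounded interval, let $a\in I$, and let $f\ge0$ be a function of the line spanned by its argument. Then*
$$\mathbb E_a\sum_{\text{roots }t\in U}\nu^I_{u_t}(a)\,f(u_t)=\int_U\varphi_a(\Sigma_a(t))\,f(\mathbf G_tv_a)\,dt.\tag{14}$$
*The number $N$ of roots in $U$ satisfies $\mathbb EN\le r|U|$ and $\mathbb EN(N-1)\le(r|U|)^2$.*

*Proof.* Fix the variables other than $d_a$. For all but finitely many values of $d_a$, the roots whose null space is not orthogonal to $v_a$ are exactly the solutions of $\Sigma_a(t)=d_a$. At such a root, the null space is the line described above. Since $\mathbf H$ is invertible, no null vector is orthogonal to every $v_a$ with $a\in I$. This gives the first claim.

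Differentiating in $t$, we find
$$\Sigma_a'(t)=\frac{\sum_{y\in I}G_t(a,y)^2}{G_t(a,a)^2}=\frac1{\nu^I_{\mathbf G_tv_a}(a)}.$$
So (14) is the change of variables $d_a=\Sigma_a(t)$. Summing over $a$ with $f=1$ bounds $\mathbb EN$.

The count $N$ is the increase across $U$ in the number of negative eigenvalues of $\mathbf H-t\mathbf V$. Let $N^{(a)}$ be the count after $d_a$ is replaced by an independent copy. By interlacing, $N-1\le N^{(a)}$. Hence
$$\mathbb EN(N-1)\le\sum_{a\in I}\mathbb E\Big[N^{(a)}\,\mathbb E_a\sum_{\text{roots }t\in U}\nu^I_{u_t}(a)\Big]\le r|U|\,\mathbb EN.\qquad∎$$

**Lemma 10.** *Let $I$ be as in Theorem 4, let $r=|I|$, and let $a$ be uniform in $I$. Then*
$$W_a:=\sum_{y\in I}G(a,y)^2\ge r^{1/2}n^{-o(1)}.$$

*Proof.* Suppose not. Then for some $\epsilon>0$ the event $W_a\le r^{1/2}n^{-2\epsilon}$ has probability bounded below along a subsequence. Let $b$ be another uniform point of $I$, and call a vector $u$ *heavy* if
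$$\nu^I_u(b)\ge r^{-3/2}n^\epsilon.$$
For $u=\mathbf G_0v_a$ we have $\nu_u^I(b)=G(a,b)^2/W_a$. So by Theorem 4, $\mathbf G_0v_a$ is heavy with probability bounded below.

Fix $\eta\in(0,1)$. Let $N^*$ be the number of roots in $U=[-\eta/r,\eta/r]$ whose null vector is heavy. For $t\in U$, the laws of $d-t\mathbf 1_I$ and $d$ differ by $O(r^{-1/2})$ in total variation. Also, $\Sigma_a(0)$ is tight by Lemma 5. Summing (14) over $a\in I$ therefore gives
$$\mathbb EN^*\ge c\eta$$
for large $n$ in the subsequence, with $c$ independent of $\eta$.

On the other hand, at a root we have $\langle v_b,u_t\rangle=t\langle\mathbf G_0v_b,\mathbf Vu_t\rangle$. By Cauchy–Schwarz,
$$\nu^I_{u_t}(b)\le t^2W_b.$$
So $N^*\ge1$ implies $W_b\ge r^{1/2}n^\epsilon$, which has vanishing probability by Lemma 8. By Lemma 9,
$$\mathbb EN^*\le\mathbb P(N^*\ge1)+\mathbb EN(N-1)\le o(1)+4\eta^2.$$
For small $\eta$ this is a contradiction. ∎

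*Proof of Theorem 1.* Let $a,b$ be independent uniform indices. Apply Theorem 4 and Lemmas 8 and 10 with $I$ equal to the whole bulk. Apply the two lemmas also to a partition of the bulk into intervals of length between $n^\kappa/3$ and $n^\kappa$. Using Lemma 5 and letting $\delta\to0$, we obtain
$$G(a,a)^2=n^{o(1)},\qquad G(a,b)^2=n^{-1+o(1)},$$
$$\sum_yG(a,y)^2=n^{1/2+o(1)},\qquad\sum_{|y-a|\le n^\kappa}G(a,y)^2=n^{\kappa/2+o(1)}.$$
If $u$ is the unit vector in the direction of $\mathbf H^{-1}v_a$, then $\nu_u(y)$ is proportional to $G(a,y)^2$. So the three limits in the theorem hold for the triple $(u,a,b)$ in place of $(u,J,J')$.

Now use Lemma 9 with $I$ the set of all indices. Then $\mathbf V$ is twice the identity and $\nu^I_u=\nu_u$. A root $t$ corresponds to the eigenvalue $\sqrt{2n}\,t$ of $\mathbf T_n^\circ$. For $|t|\le L/\sqrt{2n}$, the law of $d-t\mathbf 1$ has a density with respect to the law of $d$, with second moment at most $e^{L^2}$. So the three limits also hold with $\mathbf G_tv_a$ in place of $\mathbf H^{-1}v_a$, uniformly in such $t$.

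Fix $\epsilon>0$. For a unit vector $u$, let $p_\epsilon(u)$ be the probability over $J,J'$ that one of the three ratios in the theorem differs from its limit by more than $\epsilon$. Summing (14) over $a$ and over the two symmetry types shows that
$$\mathbb E\sum_{|\lambda|\le L}p_\epsilon(u_\lambda)=o(\sqrt n)\tag{15}$$
for $\mathbf T_n^\circ$. The law of $\mathbf T_n$ has density at most $\sqrt2$ with respect to that of $\mathbf T_n^\circ$, so (15) holds for $\mathbf T_n$ as well.

It remains to show that $\mathbb EN_L$ has order $\sqrt n$. Let $\mathfrak m$ be the expected eigenvalue counting measure of $\mathbf T_n-\xi_0\mathbf I$. The corresponding measures for $\mathbf T_n$ and $\mathbf T^\circ_n$ are the convolutions of $\mathfrak m$ with centred Gaussians of variance $1$ and $2$.

By Lemma 9, the second convolution has density at most $C\sqrt n$. Hence $\mathfrak m$ gives mass $O(\sqrt n)$ to every unit interval. By (14) and the tightness of $\Sigma_a(0)$, the expected number of roots in $[-1/n,1/n]$ is bounded below. So the same density is at least $c\sqrt n$ at some point of $[-1,1]$.

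These two bounds imply that $\mathfrak m([-C,C])\ge c\sqrt n$ for suitable constants. Convolving with the standard Gaussian gives $c\sqrt n\le\mathbb EN_L\le C\sqrt n$. Together with (15), this proves the theorem. ∎

Lemma 9 also gives $\mathbb EN_L^2=O(n)$. So an event of vanishing probability for $\mathbf T_n$ makes a vanishing contribution to the law of a typical central eigenvector. In particular, Theorem 1 is incompatible with the localization conjecture for Gaussian entries.

## Appendix

We prove Proposition 3. The first two lemmas show that the determinant of (2) is stable under suitable changes of $\mathbf O$.

**Lemma 11.** *Let $\mathbf D$ be an $m\times m$ diagonal matrix with independent Gaussian entries of variance at least $1$. Let $\mathbf M$ be a deterministic symmetric matrix, and let $\alpha,\beta\in\mathbb R^m$. Then, with an absolute constant $C$,*
$$\mathbb E\,\bigg|\log\Big|\frac{\det(\mathbf D+\mathbf M+\alpha\beta^{\top}+\beta\alpha^{\top})}{\det(\mathbf D+\mathbf M)}\Big|\bigg|\le C\big(\|\alpha\|_{4/3}\|\beta\|_{4/3}\big)^{9/10}.$$

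*Proof.* Put $t=\|\alpha\|_{4/3}\|\beta\|_{4/3}$, which we may assume is positive, and let
$$k_i=\Big(\frac{|\alpha_i|}{\|\alpha\|_{4/3}}\Big)^{2/3}+\Big(\frac{|\beta_i|}{\|\beta\|_{4/3}}\Big)^{2/3}+\frac1m,\qquad\mathbf K=\operatorname{diag}(k_i).$$
Then $\sum k_i^2\le9$ and $\|\mathbf K^{-1/2}\alpha\|_2\|\mathbf K^{-1/2}\beta\|_2\le t$. Write $\mathbf D=Z\mathbf K+\mathbf D'$, where $Z$ is a Gaussian of variance at least $1/9$ that is independent of $\mathbf D'$.

Condition on $\mathbf D'$, and multiply both matrices on each side by $\mathbf K^{-1/2}$. The logarithm becomes
$$\sum_j\log\Big|\frac{Z+\mu_j'}{Z+\mu_j}\Big|=\mathrm{p.v.}\int\frac{\zeta(x)}{Z+x}\,dx,\qquad\zeta(x)=\#\{\mu_j\le x\}-\#\{\mu_j'\le x\}.$$
Here $\mu_j$ and $\mu_j'$ are the eigenvalues of two matrices whose difference has rank at most $2$ and trace norm at most $2t$. Hence $|\zeta|\le2$ and $\int|\zeta|\le2t$.

The Hilbert transform is bounded on $L^{10/9}(\mathbb R)$, and $Z$ has a bounded density. So the expectation is at most $C\|\zeta\|_{10/9}\le Ct^{9/10}$. ∎

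**Lemma 12.** *Let $r_i$ be one plus the distance from $i$ to a set of at most $h$ real numbers. Let the $d_j$ be independent centred Gaussians with variances in $[1,2]$. Suppose that*
$$|O_{ij}|+|O'_{ij}|\le\frac{C_0}{|i-j|},\qquad|O_{ij}-O'_{ij}|\le\frac{C_0}{r_ir_j}.\tag{16}$$
*Then replacing $\mathbf O$ by $\mathbf O'$ changes $\log|\det(\mathbf D_{\rm odd}+\mathbf O\mathbf D_{\rm even}\mathbf O^{\top})|$ by at most $C(C_0,h)$ in $L^1$.*

*Proof.* List all the indices in order of increasing $r_i$. At the step for index $i$, replace those entries of row or column $i$ whose other index comes later in the list. The change is a vector $\beta$ with
$$\|\beta\|_{4/3}\le\frac{C_0}{r_i}\Big(\sum_{j:\,r_j\ge r_i}r_j^{-4/3}\Big)^{3/4}\le Cr_i^{-5/4}.$$
Let $\bar{\mathbf O}$ be the average of the matrices before and after this step. It satisfies $|\bar O_{ij}|\le C_0/|i-j|$. The step changes the operator by a matrix of the form in Lemma 11.

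- If $i$ is even, the two vectors are $d_i\bar{\mathbf O}\mathbf e_i$ and $\beta$. The first has $\ell^{4/3}$ norm at most $C|d_i|$.
- If $i$ is odd, the two vectors are $\mathbf e_i$ and $\bar{\mathbf O}\mathbf D_{\rm even}\beta$. In this case
$$\mathbb E\|\bar{\mathbf O}\mathbf D_{\rm even}\beta\|_{4/3}^{4/3}\le C\sum_k\Big(\sum_j\bar O_{kj}^2\beta_j^2\Big)^{2/3}\le C\sum_{k,j}|\bar O_{kj}\beta_j|^{4/3}\le C\|\beta\|_{4/3}^{4/3}.$$

Apply Lemma 11 conditionally on $\mathbf D_{\rm even}$, and then use Jensen's inequality. The step costs at most $Cr_i^{-9/8}$ in $L^1$, and these costs have a bounded sum. ∎

*Proof of Proposition 3.* Let $X^S$ be $X=X_n$ with the nodes in $S$ deleted. We use repeatedly Abel's bound: an alternating sum over an interval is at most the supremum of its terms in absolute value, plus their total variation.

*Step 1: restoring equal spacing.* We show that
$$\log|\det\mathbf H(X^S,d^S)|=F(d^S)+O(1).\tag{17}$$
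Write $z_i=\cos(\pi i/(n-h))$ for the nodes of $X_{n-h}$, and $y_i$ for the corresponding nodes of $X^S$. The indices split into consecutive blocks $B_0,\dots,B_h$, some possibly empty. On $B_k$ we have $y_i=\Phi_k(z_i)$, where
$$\Phi_k(\cos\theta)=\cos\Big(\theta+\frac{k\pi-h\theta}n\Big).$$
On the interval spanned by its block, $\Phi_k(z)=z+\phi_k(z)/n$, with $\phi_k$ bounded in $C^3$. This is clear in the bulk. At the two ends it holds because $\cos(s\arccos z)$ is jointly analytic near $s=z=1$.

Let $r_i$ be one plus the distance from $i$ to the nearest boundary between blocks. Put
$$\epsilon_{ij}=\log\frac{y_i-y_j}{z_i-z_j},\qquad \epsilon_{ii}=\log\Phi_k'(z_i)\quad(i\in B_k).$$
If $i$ and $j$ lie in different blocks, then $n|y_i-y_j|$ and $n|z_i-z_j|$ are both comparable to $|i-j|$. Treating $i,j$ as real variables within their blocks, we find, for $p,q\in\{0,1\}$,
$$|\partial_i^p\partial_j^q\epsilon_{ij}|\le\begin{cases}Cn^{-1-p-q}&\text{in the same block,}\\ C|i-j|^{-1-p-q}&\text{in different blocks.}\end{cases}$$
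Let $\tau_i=\sum_j(-1)^j\epsilon_{ij}$. Abel's bound, applied to each block, gives
$$|\tau_i|\le C/r_i,\qquad|\tau_{i+1}-\tau_i|\le C/r_i^2\quad\text{if $i,i+1$ are in the same block.}\tag{18}$$
By (2),
$$\log\frac{O_{ij}(X^S)}{O_{ij}(X_{n-h})}=\frac{\epsilon_{ii}+\epsilon_{jj}}2-\epsilon_{ij}+\frac{\tau_i-\tau_j}2 .$$

This expression is always at most $C/\min(r_i,r_j)$ in absolute value. If $i,j$ are in different blocks, we also have $|i-j|\ge\frac12\max(r_i,r_j)$. If they are in the same block, summing (18) shows that the expression is at most $C|i-j|/(r_ir_j)$ in absolute value. In both cases (3) yields (16), and Lemma 12 gives (17).

*Step 2: an adjacent pair.* Let $S=\{a,a+1\}$, and keep the original indices. For $i,j\notin S$, formula (2) gives
$$\log\frac{O_{ij}(X^S)}{O_{ij}(X)}=\pm\frac{\tau_i-\tau_j}2,\qquad\tau_i=\log\Big|\frac{x_i-x_a}{x_i-x_{a+1}}\Big|.$$
These $\tau_i$ satisfy (18) on each side of $S$, with $r_i=1+|i-a|$.

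Extend $\mathbf O(X^S)$ by one row and one column, indexed by the elements of $S$, whose only nonzero entry is a $1$ where they meet. As in Step 1, the extended matrix and $\mathbf O(X)$ satisfy (16). Lemma 12 gives
$$F(d)=\log|d_a+d_{a+1}|+\log|\det\mathbf H(X^S,d^S)|+O(1).$$
Together with (17), this proves (7).

*Step 3: the deterministic factor.* Let
$$\mathcal R(X)=\prod_{i\text{ odd},\ j\text{ even}}|x_i-x_j|.$$
The Gram determinant of the monomials, computed from the odd nodes, is $1/\mathcal R(X)$. Also, the weights $d_j\pi_S(x_j)/\omega_j$ are exactly those that define $\mathbf H(X^S,d^S)$. Therefore
$$D(S)=\det\mathbf H(X^S,d^S)/\mathcal R(X^S).$$
In view of (17), it remains to estimate $\mathcal R(X)/\mathcal R(X^S)$.

Let $e_j=(-1)^j$. Put $e_j'=(-1)^{j+\#\{s\in S:\,s<j\}}$ for $j\notin S$, and $e_j'=0$ for $j\in S$. Set $p=(e+e')/2$ and $q=(e-e')/2$. We have
$$\log\mathcal R(X)=\frac12\sum_{i<j}(1-e_ie_j)\log|x_i-x_j|,$$
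and the same formula holds for $X^S$, with $e'$ in place of $e$ and $i,j\notin S$. Subtracting,
$$\log\frac{\mathcal R(X)}{\mathcal R(X^S)}=\frac12\sum_{s\in S}\log\omega_s-\frac12\sum_{\substack{s,t\in S\\s<t}}\log|x_s-x_t|-\sum_{i\ne j}p_iq_j\log|x_i-x_j|.\tag{19}$$

Write $S=\{s_1<\dots<s_h\}$. The sequence $q$ is supported on the intervals $[s_{2k-1},s_{2k}]$. It equals $(-1)^j$ in their interiors and half of this at their ends. Hence $\sum q_j=0$ and $\sum p_jq_j=h/4$.

Put $\ell_{ij}=\log(n|x_i-x_j|)$ and $\ell_{ii}=0$. The last term of (19), with its sign, equals
$$-\frac h4\log n-\sum_{i,j}p_iq_j\ell_{ij}.$$
We must show that the double sum is bounded.

Fix one of the intervals $[s,t]=[s_{2k-1},s_{2k}]$, and put
$$Q_i=\sum_{j=s}^tq_j\ell_{ij}=\frac12\sum_{j=s}^{t-1}(-1)^j(\ell_{ij}-\ell_{i,j+1}).$$
For $j$ in the bulk and $i\ne j$, $\ell_{ij}$ is $\log|i-j|$ plus a smooth function of $(i/n,j/n)$. So Abel's bound gives $|Q_i|\le C$ for $i\notin(s,t)$. It also gives $|Q_{i+1}-Q_i|\le C/r^2$ when the pair $i,i+1$ is at distance $r\ge1$ from $[s,t]$.

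Thus $Q$ is bounded and has bounded variation on each side of $(s,t)$. The sequence $p$ vanishes on $(s,t)$ and has bounded partial sums. Summation by parts gives $\sum_ip_iQ_i=O(1)$. This proves (6). ∎
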